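\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Ce}{{\mathbb C}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Growth of matrix coefficients and Newton polytopes}
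\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be an irreducible unitary representation of a semisimple group over a local field. We prove that the squared $L^2$ norm of any nonzero matrix coefficient of $\pi$ on the ball of logarithmic radius $r$ has order of magnitude $r^de^{2br}$. The exponents $b$ and $d$ are read off from the Langlands data of $\pi$ and the zeros of the Plancherel density. The vectors need not be smooth or $K$-finite, and the upper bound is uniform on the unit sphere. This answers a question of Kazhdan and Yom Din about non-tempered representations.

The proof starts from an idea of Bezrukavnikov and Kazhdan, who compared the support of an element of the Hecke algebra with the degree of its Fourier transform.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a connected semisimple group over a local field $F$, Archimedean or not, of arbitrary characteristic.

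In this paper we find the order of growth, in the mean square sense, of every matrix coefficient of every irreducible unitary representation of $G$. The precise statement is Theorem \ref{main}.

It answers a question raised in \cite{KY}, which we now recall. Fix a norm on the Lie algebra of $G$, and let $G_{<r}$ be the set of $g$ such that $Ad(g)$ and $Ad(g)^{-1}$ have norm less than $e^r$. For a unitary representation $(\pi,V)$ and $v,w\in V$ put
$$\MM_{v,w}(r)=\int_{G_{<r}}|(\pi(g)v,w)|^2\,dg .$$
Pointwise decay says little about $\pi$ once arbitrary vectors are allowed. For instance, the restrictions of matrix coefficients to the split torus of $PGL(2)$ form the same space of functions for all nontrivial irreducible $\pi$ \cite[Example 1.1]{KY}. Kazhdan and Yom Din proposed to study $\MM_{v,w}$ instead. They singled out the following property of a unit vector $v_0$:
\begin{equation}\label{KYq}
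\limsup_{r\to\infty}\frac{\MM_{v,w}(r)}{\MM_{v_0,v_0}(r)}<\infty\qquad\text{for all } v,w\in V.
\end{equation}
They use it together with a F{\o}lner type condition, and the two conditions together force $\pi$ to be tempered. They asked \cite[Question 1.15]{KY} whether \eqref{KYq} alone holds for an arbitrary irreducible unitary representation.

The cases treated in \cite{KY} are tempered. They are the square integrable representations, the principal series induced from the trivial character, and the tempered representations of $SL(2,\R)$ and of certain $p$-adic $PGL(2)$. For $K$-finite vectors in a tempered representation the asymptotics of $\MM_{v,w}$ is given in \cite[Theorem 1.7]{KY} and \cite{AL}. Beyond the tempered case, the methods of \cite{Co}, \cite{CHH}, \cite{SW} transfer $L^{p+\epsilon}$ integrability from a dense set of vectors to all vectors. Such estimates do not see powers of $r$, whereas \eqref{KYq} allows no loss at all. Related results for boundary representations of hyperbolic groups and of lattices are in \cite{Bo} and \cite{BBP}.

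We show that the answer is affirmative, for every unit vector $v_0$. More precisely, for all nonzero $v,w$ we have
\begin{equation}\label{growth}
\MM_{v,w}(r)\asymp r^{d}e^{2br}\qquad (r\to\infty).
\end{equation}
To describe $b$ and $d$, write $\pi$ as the Langlands quotient attached to a tempered representation $\tau$ of a Levi subgroup and a real parameter $\nu$. The balls correspond to the dilates of a convex polytope $B$, and $b$ is the maximum of $\nu$ on $B$. The integer $d$ depends on the face where this maximum is attained, and on those zeros of the Plancherel density at $\tau$ whose roots are parallel to that face. Our subject is the case $\nu\ne0$. The tempered case of \eqref{growth} is needed as a step, and we prove it along the way to keep the argument self-contained.

The difficulty is uniformity in the $K$-types, since the usual asymptotic expansions become valid only at a distance which depends on them. We avoid these expansions by using an idea from \cite[\S 3.4]{BK}. There the filtration of a $p$-adic Hecke algebra by support is compared with the filtration by order of pole at the boundary of a compactification of the spectrum of the Bernstein center. In this way truncation to a ball becomes a condition on the degree of a Fourier transform. In \cite{BK} the comparison serves to express character values through Euler characteristics. We use it analytically, and we establish directly the forms of it that we need.

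In section \ref{sec_up} we pass from support to degree. The Fourier transform of a function on $G_{<r}$ has Newton polytope inside $rB$, whatever its $K$-types are. Its value at the non-unitary point $\nu$ can then be estimated by its Plancherel norm, as in the classical theory of Christoffel functions \cite{Ne}. The resulting bound concerns an induced representation in a norm which is not invariant. We transfer it to $\pi$ by looking at the eigenvalues of $f^**f$, a device in the spirit of \cite{CHH}.

In section \ref{sec_mult} we pass from degree to support, and use polynomials in a central element to get the lower bound for tempered representations. In section \ref{sec_cell} we apply this to the part of $\tau$ which is visible from the maximizing face. A version of Langlands' limit calculation \cite{La} on the big cell then gives the lower bound for $\pi$.

\section{Balls, polytopes and Langlands data}\label{sec_st}

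\subsection{Notation}
By restriction of scalars we may assume $F\ne\Ce$. An algebraic group and its group of $F$-points are denoted by the same letter.

We allow more general balls than in the Introduction. Fix an $F$-rational representation $\varrho:G\to GL(E)$ with finite kernel and a norm on $E$, and set
$$\ell(g)=\log\max(\|\varrho(g)\|,\|\varrho(g)^{-1}\|),\qquad G_{<r}=\{g\ |\ \ell(g)<r\}.$$
The function $\ell$ is proper, subadditive and invariant under inversion. A change of norm changes $\ell$ by a bounded function and affects none of our statements.

Let $A_0$ be a maximal split torus with centralizer $M_0$ and Weyl group $W$. Let $K$ be a maximal compact subgroup in good position with respect to $A_0$, special if $F$ is non-Archimedean. We take the norm on $E$ to be $K$-invariant. We identify $\fa=X_*(A_0)\otimes\R$ with its dual by a $W$-invariant inner product $\lb\ ,\ \rb$. Put
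$$B=\{x\in\fa\ |\ |\lb\chi,x\rb|\le1\text{ for all weights $\chi$ of $A_0$ in }E\}.$$
This is a $W$-invariant compact convex polytope with $0$ in its interior.

All Levi subgroups $M$ contain $M_0$. We write $A_M$ for the split center and $\fa_M\subset \fa$ for the corresponding subspace. The homomorphism $H_M:M\to\fa_M$ is defined by $e^{\lb\chi,H_M(m)\rb}=|\chi(m)|$ for rational characters $\chi$. Its image $\La_M$ is $\fa_M$ if $F=\R$ and a lattice otherwise. The Pontryagin dual $\widehat\La_M$ is a quotient of $\fa_M$. We abbreviate $H=H_{M_0}$. For $a\in A_0$ we have
\begin{equation}\label{ell_a}
\ell(a)=\min\{t\geq 0\ |\ H(a)\in tB\}+O(1).
\end{equation}

Let $P=MN$ be a parabolic subgroup, $\sigma$ a unitary representation of $M$ and $\la\in\fa_{M,\Ce}$. We denote by $I_P(\sigma,\la)$ the representation obtained from $\sigma\otimes e^{\lb\la,H_M\rb}$ by normalized induction. It is realized on a Hilbert space of functions on $K$ which does not depend on $\la$. Hilbert--Schmidt norms $\|\ \|_{HS}$ refer to this realization. We let $\Sigma(N)\subset\fa_M$ be the set of reduced roots of $A_M$ in $N$.

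The letters $C,c$ denote positive constants, independent of $r$, which may change from line to line.

\subsection{The Plancherel formula}
A \emph{discrete pair} $(M,\sigma)$ consists of a Levi subgroup and an irreducible unitary representation which is square integrable modulo the center. We recall three results of Harish-Chandra and Langlands. For $F=\R$ see \cite{HC}, \cite[Chapters XIII, XIV]{Kn} and \cite[Chapter 13]{Wal}. For non-Archimedean $F$ see \cite[III.4.1, V.2.1, VIII.1]{Wa}.

\smallskip

(P1) Let $(M_j,\sigma_j)$ run over representatives of discrete pairs modulo conjugation and twisting by the characters $e^{i\lb\la,H_M\rb}$. There are constants $c_j>0$ such that for bi-$K$-finite $f\in C_c^\infty(G)$
$$\|f\|_2^2=\sum_jc_j\int_{\widehat\La_{M_j}}\|I_{P_j}(\sigma_j,i\la)(f)\|_{HS}^2\,\mu(\sigma_j,\la)\,d\la .$$
For given $K$-types only finitely many $j$ contribute. The density $\mu(\sigma,\la)$ depends only on the conjugacy class of $(M,\sigma\otimes e^{i\lb\la,H_M\rb})$.

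\smallskip

(P2) Up to a positive constant, $\mu(\sigma,\la)=\prod_{\al\in\Sigma(N)}\mu_\al(\sigma,\la)$. Here $\mu_\al^{-1}$ is the scalar given by the composition of the two opposite intertwining operators of rank one attached to $\al$. The function $\mu_\al$ is real analytic and nonnegative on $\fa_M$, and depends only on $t=\lb\al,\la\rb$. If $F=\R$, it is a nonzero polynomial in $t$, possibly multiplied by $\tanh (ct)$ or $\coth (ct)$. Otherwise it is a nonzero rational function of $e^{i\lb\la,h_\al\rb}$, where $h_\al$ generates $\La_M\cap\R\al$.

\smallskip

(P3) Every irreducible tempered representation is a summand of $I_P(\sigma,0)$ for a discrete pair $(M,\sigma)$, and this pair is unique up to conjugacy.

\smallskip

We let $2k_\al$ be the order of vanishing of $\mu_\al(\sigma,\cdot)$ at $t=0$.

\subsection{The statement}
Fix an irreducible unitary representation $(\pi,V)$ of $G$. By the Langlands classification \cite{La}, \cite{Si1}, its space of $K$-finite vectors is a quotient of that of $I_Q(\tau,\nu)$. Here $Q=LU$ is a parabolic subgroup, $\tau$ is an irreducible tempered representation of $L$, and $\nu\in\fa_L$ satisfies $\lb\al,\nu\rb>0$ for all roots $\al$ in $U$. Choose $P=MN\subset Q$ with $M\subset L$, and a discrete pair $(M,\sigma)$, such that $\tau$ is a summand of $I^L_{P\cap L}(\sigma,0)$. Then $\pi$ is also a quotient of $I_P(\sigma,\nu)$.

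Put
$$b=\max_{x\in B}\lb\nu,x\rb,\qquad \Phi=\{x\in B\ |\ \lb\nu,x\rb=b\}.$$
Let $\fe$ be the linear span of $\Phi-\Phi$, and let $x_0$ be the barycenter of the face $\Phi$. We have an orthogonal decomposition $\fa=\fa_L\oplus\bigoplus_j\fa^j$, where $\fa^j$ is spanned by the roots of the $j$-th isotropic $F$-simple factor of $L$.

\begin{lem}\label{face}
a) We have $x_0\in\fa_L$ and $\fe=\fe_L\oplus\fa'$, where $\fe_L=\fe\cap\fa_L$ and $\fa'$ is the sum of some of the $\fa^j$.

b) Every root of $A_0$ in $U$ is nonnegative on $\Phi$.

c) For $x\in rB$ we have $\dist(x,r\Phi)\le C(rb-\lb\nu,x\rb)$.
\end{lem}

\begin{proof}
The Weyl group $W_L$ fixes $\nu$, so it preserves $\Phi$, $x_0$ and $\fe$. Its fixed space is $\fa_L$, and the $\fa^j$ are pairwise nonisomorphic nontrivial irreducible representations of $W_L$. This gives (a).

If $x\in\Phi$ and $\al$ is a root in $U$, then $s_\al x\in B$. Hence $\lb\nu,s_\al x\rb\le\lb\nu,x\rb$, which means that $\lb\al,x\rb\ge0$.

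For (c), write $x/r$ as a convex combination of the vertices of $B$. Let $t$ be the total weight of the vertices outside $\Phi$. Then $\dist(x/r,\Phi)\le Ct$ and $b-\lb\nu,x/r\rb\ge ct$.
\end{proof}

\begin{definition}\label{def_d}
Let $G'\subset L$ be the normal semisimple algebraic subgroup generated by the factors with $\fa^j\subset\fa'$. Set $\Sigma'=\Sigma(N\cap L)\cap\fa'$ and
$$d'=\dim(\fa_M\cap\fa')+2\sum_{\al\in\Sigma'}k_\al,\qquad d=\dim\fe_L+d'.$$
\end{definition}

If $\pi$ is tempered then $b=0$, $\fe=\fa$ and $d=\dim\fa_M+2\sum_{\al\in\Sigma(N)}k_\al$.

\begin{theorem}\label{main}
a) There is a constant $C$ such that for all $r\ge1$ and $f\in L^2(G_{<r})$
$$\|\pi(f)\|_{HS}^2\le C\,r^de^{2br}\,\|f\|_2^2.$$
In particular $\MM_{v,w}(r)\le C\,r^de^{2br}\|v\|^2\|w\|^2$ for all $v,w\in V$.

b) For all nonzero $v,w\in V$ we have $\liminf_{r\to\infty}r^{-d}e^{-2br}\MM_{v,w}(r)>0$.
\end{theorem}

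Taking $\varrho=Ad$ we obtain \eqref{growth}, and hence \eqref{KYq} for every unit vector $v_0$. Part (a) is proved in \S\ref{pf_a} and part (b) in \S\ref{pf_b}.

\begin{example}
a) For the trivial representation, $L=M_0$, $\nu$ is the half sum of positive roots and $d=\dim\Phi$. We recover the order of growth of the volume of $G_{<r}$, cf. \cite{Ma}.

b) Let $G=PGL(n)$, $\varrho=Ad$ and $0<s<1/2$. For the spherical unitary representation with $\nu=(s,0,\dots,0,-s)$ the face $\Phi$ is a cube of dimension $n-2$. We get $b=s$ and $d=(n-2)^2$.

c) Now let $n=4$ and $\nu=(s,s,-s,-s)$. Then $\Phi$ is a vertex, so $b=2s$ and $d=0$, although $\mu_\al$ vanishes at $\sigma$ for both positive roots of $L$.
\end{example}

\begin{remark}
One cannot replace \eqref{growth} by the existence of a limit. If $F$ is non-Archimedean and the norm comes from a lattice in $E$, then $\MM_{v,w}$ is constant on intervals of a fixed length. So for $b>0$ the ratio in (b) oscillates.
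\end{remark}

\section{From support to degree}\label{sec_up}

In this section $\La=\La_M$, and $\varpi(x)=\prod_{\al\in\Sigma(N\cap L)}\lb\al,x\rb^{k_\al}$ for $x\in \fa_{M,\Ce}$.

\subsection{The Newton polytope of a Fourier transform}

\begin{lem}\label{newton}
Let $f\in C_c^\infty(G_{<r})$, and let $u,u'$ be $K$-finite vectors in the induced space. There is a finite complex measure $\omega$ on $\La\cap rB$ such that
$$(I_P(\sigma,\la)(f)u,u')=\int e^{\lb\la,x\rb}d\omega(x)\qquad(\la\in\fa_{M,\Ce}).$$
\end{lem}

\begin{proof}
For $k\in K$ and $g\in G$ write $kg=mn\kappa$ with $m\in M$, $n\in N$, $\kappa\in K$. The left hand side equals
$$\int_G\int_Kf(g)\,e^{\lb\la,H_M(m)\rb}\delta_P(m)^{1/2}(\sigma(m)u(\kappa),u'(k))\,dk\,dg.$$
So it is enough to check that $H_M(m)\in\ell(g)B$.

The group $P$ preserves a filtration of $E$ whose graded pieces are the weight spaces $E_\chi$ of $A_M$, and $N$ acts trivially on these pieces. The determinant of $mn$ on $E_\chi$ has absolute value $\exp(\dim E_\chi\cdot\lb\chi,H_M(m)\rb)$. Since $\ell(mn)=\ell(g)$, the absolute values of the eigenvalues of $\varrho(mn)$ lie between $e^{-\ell(g)}$ and $e^{\ell(g)}$. Thus $|\lb\chi,H_M(m)\rb|\le\ell(g)$ for all $\chi$. Every weight of $A_0$ restricts to some $\chi$, so the claim follows.
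\end{proof}

\subsection{Evaluation at the point $\nu$}

\begin{prop}\label{eval}
For all $r\ge1$ and all bi-$K$-finite $f\in C_c^\infty(G_{<r})$ we have
$$\|I_P(\sigma,\nu)(f)\|^2_{HS}\le Cr^de^{2br}\|f\|_2^2,$$
where $C$ does not depend on $r$ or $f$.
\end{prop}

We need two lemmas.

\begin{lem}\label{minor}
There is a finite linear combination $p(\la)$ of exponentials $e^{\lb\la,x\rb}$, $x\in\La$, with the following properties. First, $|p(i\la)|^2\le C\mu(\sigma,\la)$ for $\la\in\fa_M$. Second, the lowest term of the Taylor series of $\xi\mapsto p(\nu+\xi)$ is a nonzero multiple of $\varpi(\xi)$.
\end{lem}

\begin{proof}
Fix $\al\in\Sigma(N)$. Let $\la_1,\dots,\la_s$ be the zeros of $\mu_\al$ on the line $\R\al$, and let $2m_1,\dots,2m_s$ be their orders. If $F$ is non-Archimedean we take the zeros modulo the periods of $e^{i\lb\la,h_\al\rb}$. If $F=\R$ we choose a nonzero $h_\al\in\R\al$ so short that $|\lb\la_j,h_\al\rb|<\pi$ for all $j$. Set
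$$p_\al(\la)=\prod_j\bigl(e^{\lb\la,h_\al\rb}-e^{i\lb\la_j,h_\al\rb}\bigr)^{m_j},\qquad p=\prod_{\al\in \Sigma(N)} p_\al.$$
By (P2) we have $|p_\al(i\la)|^2\le C\mu_\al(\sigma,\la)$. For $F=\R$ this uses that $\mu_\al$ is bounded away from zero for large $|t|$.

If $\al$ is a root in $U$ then $\lb\nu,h_\al\rb\ne0$, so $p_\al(\nu)\ne0$. If $\al$ is a root in $L$ then $p_\al(\nu+\xi)=p_\al(\xi)$, and its lowest term is a nonzero multiple of $\lb\al,\xi\rb^{k_\al}$.
\end{proof}

\begin{lem}\label{volume}
For $r\ge1$ we have $\int_{\La\cap rB}\varpi(x)^2e^{2\lb\nu,x\rb}dx\le Cr^de^{2br}$, where $dx$ is a Haar measure on $\La$.
\end{lem}

\begin{proof}
We have $\fa_M=\fa_L\oplus\bigoplus_j(\fa_M\cap\fa^j)$. By Lemma \ref{face}(a), every $x\in\fa_M\cap rB$ can therefore be written as $rx_0+y+z$, with $y\in\fa_M\cap\fe$ and $z\in\fa_M\cap\fe^\perp$. Here $|y|\le Cr$. By Lemma \ref{face}(c), $\lb\nu,x\rb\le rb-c|z|$.

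For $\al\in\Sigma'$ we have $|\lb\al,x\rb|\le Cr$. Any other $\al\in\Sigma(N\cap L)$ is orthogonal to $x_0$ and to $\fe$, so $|\lb\al,x\rb|\le C|z|$. Thus the integrand is at most
$$C\,r^{2\sum_{\Sigma'}k_\al}\,e^{2br}e^{-c|z|}.$$
Integrating over $y$ and $z$ gives the claim, because $\dim(\fa_M\cap\fe)=\dim\fe_L+\dim(\fa_M\cap\fa')$. If $\La$ is a lattice, the sum of this majorant is at most a constant times its integral over a slightly larger range of $y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{eval}]
Let $\phi(\la)=(I_P(\sigma,\la)(f)u,u')$. By (P1) and Lemma \ref{minor}, the function $(p\phi)(i\la)$ lies in $L^2(\widehat\La)$. Combining this with Lemma \ref{newton} and the Plancherel theorem for $\La$, we get
$$(p\phi)(\la)=\int_\La e^{\lb\la,x\rb}\psi(x)\,dx,\qquad
\|\psi\|_2^2\le C\int_{\widehat\La}|\phi(i\la)|^2\mu(\sigma,\la)\,d\la.$$
Here $\psi$ is supported in $(r+r_0)B$, where $r_0$ depends only on $p$.

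Apply the differential operator $\varpi(\partial)=\prod_{\al\in\Sigma(N\cap L)}\partial_\al^{k_\al}$ and evaluate at $\nu$. The constant $\varpi(\partial)\varpi$ is positive, since $\varpi$ is a nonzero real homogeneous polynomial. Hence Lemma \ref{minor} gives
$$\gamma\,\phi(\nu)=\int_\La\varpi(x)e^{\lb\nu,x\rb}\psi(x)\,dx,$$
with a constant $\gamma\ne0$ depending only on $p$. By the Cauchy--Schwarz inequality and Lemma \ref{volume},
$$|\phi(\nu)|^2\le Cr^de^{2br}\int_{\widehat\La}|\phi(i\la)|^2\mu(\sigma,\la)\,d\la .$$
The constant is independent of $f$, $u$ and $u'$. Sum over $u,u'$ in an orthonormal basis of $K$-finite vectors. By (P1), the sum of the integrals on the right is at most $C\|f\|_2^2$.
\end{proof}

\subsection{Proof of part (a) of Theorem \ref{main}}\label{pf_a}
Write $I=I_P(\sigma,\nu)$ and $f^*(g)=\overline{f(g^{-1})}$. The next lemma shows that the other constituents of $I$, which need not be unitary, do no harm.

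\begin{lem}\label{eigen}
For bi-$K$-finite $f\in C_c^\infty(G)$ we have
$$\|\pi(f)\|_{HS}^2\le\|I(f^*)\|_{HS}\,\|I(f)\|_{HS}.$$
\end{lem}

\begin{proof}
Let $e$ be the projector onto a finite set of $K$-types, chosen so that $e*f*e=f$. The space $I(e)I$ is finite dimensional. It maps onto $\pi(e)V$, compatibly with the action of $f^**f$. So the eigenvalues of $\pi(f^**f)$ on $\pi(e)V$, counted with multiplicity, are among those of $T=I(f^*)I(f)$ on $I(e)I$.

Since $\pi$ is unitary, the former add up to $\|\pi(f)\|_{HS}^2$. Choose an orthonormal basis of $I(e)I$ in which $T$ is triangular. We see that the sum of the absolute values of all eigenvalues of $T$ is at most its trace norm. The trace norm is at most $\|I(f^*)\|_{HS}\|I(f)\|_{HS}$.
\end{proof}

The function $f^*$ has the same $L^2$ norm as $f$ and is supported in the same ball. So Lemma \ref{eigen} and Proposition \ref{eval} prove the first inequality in (a) for bi-$K$-finite smooth $f$. Such functions are dense in $L^2(G_{<r})$, which gives the general case. For the second inequality, take $f$ to be the complex conjugate of $(\pi(g)v,w)$ on $G_{<r}$. \qed

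\medskip

As a consequence, part (b) has to be checked for only one pair of vectors.

\begin{lem}\label{spread}
If the inequality in Theorem \ref{main}(b) holds for one pair $v_0,w_0$, then it holds for all nonzero $v,w$.
\end{lem}

\begin{proof}
Let $v\ne0$ and $\epsilon>0$. By irreducibility there is a finite sum $\sum c_j\pi(g_j)v$ within distance $\epsilon$ of $v_0$. Part (a) and the subadditivity of $\ell$ give
$$\MM_{v_0,w_0}(r)^{1/2}\le\sum_j|c_j|\,\MM_{v,w_0}(r+\ell(g_j))^{1/2}+C\epsilon\, r^{d/2}e^{br},$$
with $C$ independent of $\epsilon$. For small $\epsilon$ and large $r$, the last term is at most half of the left hand side. Thus (b) holds for $v,w_0$. Now repeat the argument in the second variable.
\end{proof}

\section{From degree to support}\label{sec_mult}

\begin{prop}\label{temp}
Theorem \ref{main}(b) holds when $\pi$ is tempered.
\end{prop}

We prove this by constructing functions of small $L^2$ norm, supported in a given ball, which fix a vector of $\pi$. Throughout the section $\pi$ is a summand of $I_P(\sigma,0)$.

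\subsection{Central multipliers}
Choose a self-adjoint idempotent $e$ with $\pi(e)\ne0$ as follows. For $F=\R$ it is the projector onto a $K$-type. Otherwise it is the projector onto the fixed vectors of an open compact subgroup, multiplied by the projector onto the Bernstein block of $\pi$. Let $\HH=e*C_c^\infty(G)*e$. Only finitely many $j$ contribute to (P1) for $f\in\HH$, and we consider only those $j$. Put $I_j(\la)=I_{P_j}(\sigma_j,i\la)$.

We use a Euclidean space $\fv$, a discrete group $\Gamma$ acting properly on $\fv_\Ce$, and an algebra $\ZZ$ of $\Gamma$-invariant entire functions. The elements of $\Gamma$ have the form $\xi\mapsto s\xi+i\eta$, where $s$ lies in a finite subgroup of $O(\fv)$ and $\eta\in\fv$. These objects are defined as follows.

\begin{itemize}
\item For non-Archimedean $F$, let the block be that of a unitary cuspidal pair $(M_c,\sigma_c)$. Then $\fv=\fa_{M_c}$. The group $\Gamma$ consists of the maps $\xi\mapsto s\xi+i\eta$ such that $s$ normalizes $M_c$ and $s\sigma_c\cong\sigma_c\otimes e^{i\lb\eta,H_{M_c}\rb}$. The algebra $\ZZ$ is the center of the block. By \cite{Be} it is the algebra of $\Gamma$-invariant regular functions on the torus of unramified characters of $M_c$.

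\item For $F=\R$, let $\fh$ be the real span of the coroots in the complexification of a maximally split Cartan subalgebra. Then $\fv=\fh^*$ and $\Gamma$ is the complex Weyl group. The algebra $\ZZ$ consists of the Laplace transforms of functions in $C_c^\infty(\fh)^\Gamma$.
\end{itemize}

The cuspidal support, respectively the infinitesimal character, of $I_j(\la)$ is the $\Gamma$-orbit of a point $\theta_j(\la)=\theta_j(0)+i\iota_j(\la)$. Here $\iota_j:\fa_{M_j}\to\fv$ is linear and injective. Let $X\subset\fv_\Ce$ be the union of all these orbits, and let $\theta\in X$ represent the orbit attached to $\pi$. We need two properties of $\ZZ$.

\smallskip

(Z1) For $z\in\ZZ$ and $f\in\HH$ there is $z\cdot f\in\HH$ with $I_j(\la)(z\cdot f)=z(\theta_j(\la))I_j(\la)(f)$ for all $j,\la$. The radius of the support of $z\cdot f$ exceeds that of $f$ by at most a constant depending only on $z$.

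For non-Archimedean $F$ this holds because $z\cdot f=(ze)*f$ and $ze$ has compact support. For $F=\R$ it is Arthur's multiplier theorem \cite[Theorem III.4.2]{Ar}. In that case the radius is measured by the distance in $G/K$, which is comparable to $\ell$.

\smallskip

(Z2) One can prescribe finite jets of an element of $\ZZ$ at finitely many points in distinct $\Gamma$-orbits, provided the jets are invariant under the stabilizers. Also, elements of $\ZZ$ vanish at infinity on $X/\Gamma$.

The first claim follows by interpolation and averaging. The second is the Riemann--Lebesgue lemma if $F=\R$. Otherwise $X/\Gamma$ is compact.

\smallskip

Let $\A$ be the algebra of functions on $X/\Gamma$ generated by the constants, by $\ZZ$ and by the complex conjugates of elements of $\ZZ$. Property (Z1) extends to $\A$: since the $I_j(\la)$ are unitary, we can take $\bar z\cdot f=(z\cdot f^*)^*$. Set $\Delta(\xi)=\min(1,\dist(\xi,\Gamma\theta))$.

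\begin{lem}\label{peak}
There is a real valued $q\in\A$ with $q(\theta)=0$ and $c\Delta^2\le q\le C$ on $X$.
\end{lem}

\begin{proof}
By (Z2), choose $z\in\ZZ$ with $z(\theta+\zeta)=-\lb\zeta,\zeta\rb+O(|\zeta|^3)$, where the form is extended bilinearly. The real parts of the points of $X$ form a finite set. So a point of $X$ close to $\theta$ has the form $\theta+i\eta$ with $\eta\in\fv$. It follows that $\operatorname{Re}z\ge\Delta^2/2$ on $\{\Delta<\epsilon\}\cap X$ for some $\epsilon>0$.

By (Z2) and the Stone--Weierstrass theorem, there is a real valued $y\in\A$ with $y(\theta)=0$ and $|y|\ge1$ on $\{\Delta\ge\epsilon\}\cap X$. Take $q=\operatorname{Re}z+(1+\sup_X|z|)\,y^2$.
\end{proof}

\subsection{Proof of Proposition \ref{temp}}
Choose $q_0>0$ with $q\le q_0$. Define the Fej\'er polynomial $\phi_n$, of degree $n-1$, by
$$\phi_n(q_0\sin^2t)=\Bigl(\frac{\sin nt}{n\sin t}\Bigr)^2.$$
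Then $q_n=\phi_n(q)^{d+1}\in\A$ satisfies
\begin{equation}\label{fejer}
q_n(\theta)=1,\qquad |q_n|^2\le C(1+n\Delta)^{-4(d+1)}\ \text{ on }X.
\end{equation}

The set $S$ of pairs $(j,\la_0)$ with $\la_0\in\widehat\La_{M_j}$ and $\theta_j(\la_0)\in\Gamma\theta$ is finite. The corresponding representations $I_j(\la_0)$ are finite direct sums of irreducible ones. By the density theorem there is $h\in\HH$ with $\pi(h)=\pi(e)$ which acts by zero on each of these summands not isomorphic to $\pi$. Let $f_0$ be the $(d+1)$-st convolution power of $h$, and put $f_n=q_n\cdot f_0$. Then $\pi(f_n)=\pi(e)$. By (Z1), $f_n$ is supported in $G_{<Cn}$.

We claim that $\|f_n\|_2^2\le Cn^{-d}$. Compute the norm by (P1), and split the integral into three kinds of pieces.

Outside fixed small neighborhoods of the points of $S$ we have $\Delta\ge c$. By \eqref{fejer}, this part contributes at most $Cn^{-4(d+1)}\|f_0\|_2^2$.

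Near $(j,\la_0)\in S$ write $\la=\la_0+\eta$, so that $\Delta(\theta_j(\la))\ge c|\eta|$. Suppose first that $\pi$ does not occur in $I_j(\la_0)$. Then $I_j(\la_0)(h)=0$, and hence $\|I_j(\la)(f_0)\|_{HS}\le C|\eta|^{d+1}$. The integrand is at most
$$C(1+n|\eta|)^{-4(d+1)}|\eta|^{2(d+1)}\le Cn^{-2(d+1)}.$$

Suppose now that $\pi$ occurs in $I_j(\la_0)$. By (P3), the inducing pair is conjugate to $(M,\sigma)$. So $\dim\fa_{M_j}=\dim\fa_M$ and $\mu(\sigma_j,\la)\le C|\eta|^{2k}$, where $k=\sum_{\al\in\Sigma(N)} k_\al$. Since $d=\dim\fa_M+2k$, the contribution is at most
$$C\int_{\fa_M}(1+n|\eta|)^{-4(d+1)}|\eta|^{2k}d\eta\le Cn^{-d}.$$
This proves the claim.

For a unit vector $v\in\pi(e)V$ we now have
$$1=|(\pi(f_n)v,v)|^2\le\|f_n\|_2^2\,\MM_{v,v}(Cn)\le Cn^{-d}\MM_{v,v}(Cn).$$
As $\MM_{v,v}$ is nondecreasing, (b) holds for the pair $v,v$. Lemma \ref{spread} finishes the proof. \qed

\section{Calculations on the big cell}\label{sec_cell}

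From now on $\nu\ne0$. Let $\bar U$ be the unipotent radical of the parabolic subgroup opposite to $Q$, and let $\delta=\delta_Q$. The balls $G'_{<R}$ are defined by the restriction of $\ell$ to $G'$. For a function of the variable $h\in G'$ we denote by $\|\ \|_R$ its norm in $L^2(G'_{<R})$.

\subsection{Restriction to $G'$}

\begin{lem}\label{restr}
a) For all vectors $x,x'$ of $\tau$ and all $R\ge1$ we have
$$\|(\tau(h)x,x')\|_R\le CR^{d'/2}\|x\|\|x'\|.$$

b) For every $x'\ne0$ there are a smooth vector $x$ of $\tau$ and $c>0$ such that $\|(\tau(h)x,x')\|_R\ge cR^{d'/2}$ for all large $R$.
\end{lem}

\begin{proof}
Let $G''\subset L$ be generated by the connected center and the simple factors not contained in $G'$. Put $M'=M\cap G'$ and $M''=M\cap G''$. The product maps $G'\times G''\to L$ and $M'\times M''\to M$ are central isogenies.

The pullback of an irreducible admissible representation under a central isogeny is a finite direct sum of irreducible ones. For non-Archimedean $F$ see \cite{Si2}, \cite{He}; for $F=\R$ the image has finite index. Square integrability modulo the center is preserved, by the criterion in terms of exponents. Thus $\sigma$ pulls back to a finite sum $\bigoplus_j\sigma'_j\otimes\sigma''_j$, where the $(M',\sigma'_j)$ are discrete pairs for $G'$.

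A central isogeny identifies flag varieties and unipotent radicals. Hence $I^L_{P\cap L}(\sigma,0)$ pulls back to $\bigoplus_jI^{G'}(\sigma'_j,0)\otimes I^{G''}(\sigma''_j,0)$. The same holds for unramified twists, compatibly with intertwining integrals. So for $\al\in\Sigma'$ the functions $\mu_\al$ attached to $\sigma$ and to $\sigma'_j$ are proportional. Also $\fa_{M'}=\fa_M\cap\fa'$.

It follows that $\tau|_{G'}$ is a Hilbert direct sum of copies of finitely many irreducible tempered representations. For each of them the exponents of Theorem \ref{main}, applied to $G'$, are $0$ and $d'$. Part (a) of that theorem gives $\|\tau(f)\|\le CR^{d'/2}\|f\|_2$ for $f\in L^2(G'_{<R})$. This implies (a).

For (b), choose an irreducible summand of $\tau|_{G'}$ on which $x'$ has a nonzero projection, and a nonzero vector $x_1$ in it. Proposition \ref{temp} gives the required inequality for $x_1$. By (a) it persists for any smooth vector $x$ close enough to $x_1$.
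\end{proof}

\subsection{A pair of test vectors}

\begin{prop}\label{test}
There are vectors $v,w\in V$, constants $c,R_0>0$, a compact set $Y\subset\bar U$, and compact neighborhoods of the identity $\NN,\bar\Omega\subset\bar U$ and $\Omega\subset Q$, with the following property. Suppose that $a\in A_L$ and $R\ge R_0$ satisfy
\begin{equation}\label{contract}
(ah)Y(ah)^{-1}\subset\NN\qquad\text{for all }h\in G'_{<R}.
\end{equation}
Then for all $\bar y\in\bar\Omega$ and $q\in\Omega$ we have
$$\|(\pi(\bar y\,a\,h\,q)v,w)\|_R\ge c\,\delta(a)^{-1/2}e^{\lb\nu,H(a)\rb}R^{d'/2}.$$
\end{prop}

\begin{proof}
We view vectors of $I_Q(\tau,\pm\nu)$ as functions on $G$, on which $G$ acts by right translation. The invariant pairing between the two representations is $\int_{\bar U}(u(\bar n),u'(\bar n))\,d\bar n$.

The quotient map to $\pi$ is defined on all smooth vectors of $I_Q(\tau,\nu)$; we denote it by $\mathrm{pr}$. For $F=\R$ this is the Casselman--Wallach theorem \cite[Chapter 11]{Wal}, and $\mathrm{pr}$ is continuous. Let $w\in V$ be nonzero and $K$-finite. The functional $u\mapsto(\mathrm{pr}(u),w)$ is the pairing with a nonzero $K$-finite vector $u'\in I_Q(\tau,-\nu)$. After translating $w$ by an element of $K$, we may assume that $x'=u'(1)\ne0$.

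Take $x$ as in Lemma \ref{restr}(b), and $\varphi\in C_c^\infty(\bar U)$ with $\int\varphi=1$. Let $u$ be the smooth vector supported on $Q\bar U$ with $u(\bar n)=\varphi(\bar n)x$. Put $v=\mathrm{pr}(u)$. For $q$ near $1$, the functions $\bar n\mapsto u(\bar nq)$ are supported in a fixed compact set $Y\subset\bar U$. They converge uniformly to $u|_{\bar U}$ as $q\to1$.

For $m\in L$, the substitution $\bar n\mapsto m\bar nm^{-1}$ in the pairing gives
$$(\pi(\bar ymq)v,w)=\delta(m)^{-1/2}e^{\lb\nu,H_L(m)\rb}\int_Y\bigl(\tau(m)u(\bar nq),\,u'(m\bar nm^{-1}\bar y^{-1})\bigr)\,d\bar n.$$
Take $m=ah$. Then $\delta(m)=\delta(a)$ and $H_L(m)=H(a)$, and $\tau(a)$ is a scalar of absolute value one. Up to this scalar, the integral equals $(\tau(h)x,x')+E_1+E_2$, where
\begin{align*}
E_1&=\int_Y\bigl(\tau(h)(u(\bar nq)-u(\bar n)),\,x'\bigr)\,d\bar n,\\
E_2&=\int_Y\bigl(\tau(h)u(\bar nq),\,u'(m\bar nm^{-1}\bar y^{-1})-x'\bigr)\,d\bar n.
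\end{align*}
By the choice of $x$, it remains to show that for any $\epsilon>0$ the neighborhoods can be chosen so that $\|E_1\|_R$ and $\|E_2\|_R$ are at most $\epsilon R^{d'/2}$.

For $E_1$ this follows from Lemma \ref{restr}(a) and Minkowski's inequality, once $\Omega$ is small.

In $E_2$, the point $z=m\bar nm^{-1}\bar y^{-1}$ lies in $\NN\bar\Omega^{-1}$ by \eqref{contract}. If $F$ is non-Archimedean then $u'$ is locally constant, so $E_2=0$ for small $\NN$ and $\bar\Omega$.

If $F=\R$ we must take into account that $z$ depends on $h$. Identify $\bar U$ with its Lie algebra, multiply $u'|_{\bar U}$ by a smooth cutoff function equal to $1$ near the origin, and expand in a Fourier series on a cube. Near the origin we obtain
$$u'(z)-x'=\sum_k(e^{ik\cdot z}-1)\,x'_k,\qquad\sum_k|k|\,\|x'_k\|<\infty,$$
where the vectors $x'_k$ do not depend on $z$. If $\NN\bar\Omega^{-1}$ lies in a small ball $|z|\le\eta$, then
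$$|E_2|\le\eta\sum_k|k|\int_Y|(\tau(h)u(\bar nq),x'_k)|\,d\bar n.$$
Lemma \ref{restr}(a) now gives $\|E_2\|_R\le C\eta R^{d'/2}$, with $C$ independent of $\eta$.
\end{proof}

\subsection{Proof of part (b) of Theorem \ref{main}}\label{pf_b}
In view of Proposition \ref{temp} and Lemma \ref{spread}, it suffices to treat the vectors $v,w$ of Proposition \ref{test}.

The point $x_0$ lies in the relative interior of $\Phi$. So there is $\epsilon>0$ such that $x_0+y\in\Phi$ for all $y\in\fe$ with $|y|\le2\epsilon$. By the Cartan decomposition, every $h\in G'$ can be written as $k_1a'k_2$. Here $k_1,k_2$ lie in a fixed compact subset of $G'$, and $a'\in A_0\cap G'$ satisfies $H(a')\in\fa'$ and $|H(a')|\le C(1+\ell(h))$. Put $R=\epsilon' r$, with $\epsilon'>0$ so small that $|H(a')|\le\epsilon r$ for $h\in G'_{<R}$ and large $r$.

Choose $c_0$ such that every point of $\fa_L$ is within $c_0$ of $H(A_L)$. Let $T>0$ be a constant, to be fixed below. In the ball of radius $\epsilon r$ in $\fe_L$ choose at least $cr^{\dim\fe_L}$ points $y$ at mutual distances at least $2c_0+3$. For each of them choose $a\in A_L$ with
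$$|H(a)-(rx_0+y+T\nu)|\le c_0.$$
Let $D_r$ be the set of these elements $a$.

For $a\in D_r$ and $h=k_1a'k_2\in G'_{<R}$ we have $ah=k_1(aa')k_2$, and
\begin{equation}\label{near}
\dist(H(aa'),\ r\Phi+T\nu)\le c_0.
\end{equation}
By Lemma \ref{face}(b), it follows that $\lb\al,H(aa')\rb\ge cT-C$ for every root $\al$ in $U$, with constants independent of $T$ and $r$. Fix $T$ large. Then \eqref{contract} holds for all $a\in D_r$ and all large $r$. Moreover, \eqref{near} and \eqref{ell_a} give $\ell(ah)\le r+C$, and the choice of $a$ gives $\lb\nu,H(a)\rb\ge br-C$.

Choose compact neighborhoods of the identity $\Omega_L\subset L$ and $\Omega_U\subset U$ such that $\Omega_L\Omega_U\subset\Omega$ and $|H_L|\le1$ on $\Omega_L$. The sets
$$\bar\Omega\cdot aG'_{<R}\Omega_L\cdot\Omega_U\subset\bar ULU,\qquad a\in D_r,$$
are contained in $G_{<r+C}$. They are pairwise disjoint, because the values of $H_L$ on their middle factors are different. On $\bar ULU$ the Haar measure of $G$ is $\delta(m)\,d\bar y\,dm\,dy$. Furthermore, for a nonnegative function $\psi$ on $L$ we have
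$$\int_{\Omega_L}\int_{G'_{<R}}\psi(hl)\,dh\,dl\le\operatorname{vol}_{G'}(G'\cap\Omega_L\Omega_L^{-1})\int_{G'_{<R}\Omega_L}\psi(m)\,dm.$$
Using these facts and then Proposition \ref{test}, we obtain for large $r$
\begin{align*}
\MM_{v,w}(r+C)&\ge c\sum_{a\in D_r}\delta(a)\int_{\bar\Omega}\int_{\Omega_L}\int_{\Omega_U}\|(\pi(\bar y\,a\,h\,l\,y)v,w)\|_R^2\,dy\,dl\,d\bar y\\
&\ge c\sum_{a\in D_r}e^{2\lb\nu,H(a)\rb}R^{d'}\ \ge\ c\,r^{\dim\fe_L+d'}e^{2br}.
\end{align*}
Since $d=\dim\fe_L+d'$, this proves part (b) and completes the proof of the Theorem. \qed

\end{document}
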